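# The onset of chaos in planar optimal matching

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two samples of $n$ independent uniform points in a flat two-dimensional torus are matched so as to minimize the sum of squared distances. Each point is then resampled at rate one. We prove that the optimal matching passes from stability to chaos at time $1/\log n$. The proportion of the original pairs that are matched at time $t$ tends to one if and only if $t\log n\to0$, and to zero if and only if $t\log n\to\infty$. Its mean has exact order $(1+t\log n)^{-1}$ for all $t\le1$. Chaos follows from a linearization of the matching whose error is bounded uniformly in $n$. Stability follows from an exact description of an optimal dual solution by a weighted spanning tree.

## 1. Introduction

The minimizer of a random cost function may or may not survive a small change in the data. If resampling a vanishing fraction of the data replaces nearly all of the minimizer, the problem is called *chaotic*, and one wants to know how small this fraction may be.

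Chatterjee [8] related chaos in Gaussian models to superconcentration. The transition itself has been located in rather few models. Bordenave, Lugosi and Zhivotovskiy [5] located it for the top eigenvector of a Wigner matrix, and Ganguly and Hammond [11] did so, up to a subpolynomial factor, for geodesics in Brownian last passage percolation. In combinatorial optimization, Aldous [2] proved that near-optimal solutions of the mean-field assignment problem are close to the optimal one. Chatterjee and Ray [9] studied the effect of resampling a single input in several problems, among them the Euclidean travelling salesman problem.

Our subject is the Euclidean assignment problem in its critical dimension, which is two. Ajtai, Komlós and Tusnády [1] discovered that matched points are farther apart than neighbouring points by a factor of order $\sqrt{\log n}$. Caracciolo, Lucibello, Parisi and Sicuro [6] explained this by linearizing the Monge–Ampère equation, and Ambrosio, Stra and Trevisan [4] confirmed their prediction for the leading term of the cost. For transport between one sample and Lebesgue measure, the linearization of the displacement is justified in [3, 13, 14].

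These results describe roughly where a point is sent. They do not determine whether it keeps its partner when the data change. Goldman, Huesmann and Otto [14] point to the need to control the dependence of the optimal coupling on distant points. To our knowledge, neither stability nor chaos was known for this model in any nontrivial range of noise. We determine the transition, with no gap between the two regimes.

### 1.1 The optimal matching

Set $L=\sqrt n$, and let $\mathbb T=\mathbb R^2/L\mathbb Z^2$, with distance $\|x-y\|$. Let $X_1,\dots,X_n,Y_1,\dots,Y_n$ be independent uniform points of $\mathbb T$, so that each sample has unit density. The *optimal matching* is the almost surely unique permutation $M$ of $[n]=\{1,\dots,n\}$ that minimizes
$$\tfrac12\sum_{i=1}^n\|X_i-Y_{M(i)}\|^2 .$$
We write $H$ for the minimum. The *displacement* $D_i\in\mathbb R^2$ is the shortest vector with $Y_{M(i)}=X_i+D_i$.

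### 1.2 The dynamics

Each of the $2n$ points carries an independent Poisson clock of rate one. When the clock rings, the point moves to a fresh uniform location. This process is stationary and reversible. A superscript $t$ indicates an object at time $t$. The *overlap* and its mean are
$$\mathcal O_n(t)=\frac1n\,\#\{i:M^t(i)=M^0(i)\},\qquad q_n(t)=\mathbb E\,\mathcal O_n(t).$$
By exchangeability, $q_n(t)=\sum_j\mathbb P(M^0(1)=j,\,M^t(1)=j)$. Reversibility makes this a mixture of the functions $e^{-\lambda t}$, $\lambda\ge0$. In particular, $q_n$ is convex and non-increasing.

### 1.3 Main result

**Theorem 1.1.** *There are positive constants $c,C,n_0$ such that the following holds for $n\ge n_0$, $t\in(0,1]$ and $\tau=t\log n$.*

1. *If $\tau\le1/2$, then*
$$c\,\tau\;\le\;1-q_n(t)\;\le\;C\big(\log\tau^{-1}\big)^{-1/6}.$$
2. *For every such $t$,*
$$\frac{c}{1+\tau}\;\le\;q_n(t)\;\le\;\frac{C}{1+\tau}.$$

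Since $0\le\mathcal O_n\le1$ and $q_n$ is monotone, the next statement is immediate.

**Corollary 1.2.** *For any sequence $t_n\geq 0$, the overlap $\mathcal O_n(t_n)$ tends to one in probability if and only if $t_n\log n\to0$. It tends to zero in probability if and only if $t_n\log n\to\infty$.*

We do not claim that the rates in Theorem 1.1(1) are optimal. Whether $q_n(\tau/\log n)$ converges for fixed $\tau$ is left open.

## 2. A heuristic for the critical time, and a guide to the proof

### 2.1 Why the time is $1/\log n$

This subsection is not used in the proofs. Regard the two samples as charges of opposite sign. According to [6], the displacement is close to the electric field, to which a charge at distance $r$ contributes order $1/r$. Resampling a fraction $t$ of the charges changes the field at a given place by a vector whose variance has order
$$t\int_1^L r^{-2}\,r\,dr\asymp\tau .$$
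When $\tau\gg1$, the new partner of a point is thus one of roughly $\tau$ candidates. When $\tau\ll1$, the change is much smaller than the spacing between points, and the partner should be retained.

### 2.2 The two arguments

To make the first inference rigorous for every $\tau\gg1$, we need a linearization whose error does not grow with $n$. Proposition 4.1 provides one. In it, the field of each sample is evaluated at the endpoint of the pair that belongs to that sample.

The second inference needs a different argument, because an error of order one is enough to change a partner. We measure the time-$t$ matching against an optimal dual solution at time zero, and find that its mean slack per pair is $O(\tau)$. It then remains to show that matchings of small slack are close to the optimum. A reduction of this kind, from stability in time to a static statement about near-optimizers, is also made in [11].

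The pairs of zero slack form a tree. A matching of small slack can differ from the optimum only by using a near tie, or by shifting partners along a branch of this tree. We show that near ties are rare, and that few vertices have long branches below them.

### 2.3 Structure of the paper, and notation

Section 3 constructs the dual solution and proves that it is regular at large scales. Section 4 proves Theorem 1.1(2). Section 5 reduces Theorem 1.1(1) to two propositions about the tree, which are derived in Section 6.

Throughout, $n$ is large, and constants do not depend on $n$. A *lift* of a point of $\mathbb T$ is a preimage in $\mathbb R^2$. Functions and measures on $\mathbb T$ are identified with periodic ones on $\mathbb R^2$. We write $\mu_X=\sum_i\delta_{X_i}$, and similarly $\mu_Y$. We fix a smooth radial probability density $\eta$ supported in the unit disc, and set $\eta_r=r^{-2}\eta(\cdot/r)$.

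A random field is *stationary* if it is a function of the samples that commutes with their common translation. For such a field, $\|f\|_p=(\mathbb E|f(0)|^p)^{1/p}$. If $f\ge0$ is stationary, then averaging over labels and over $\mathbb T$ gives
$$\mathbb E\,(\eta*f)(X_1)=\mathbb E\big[(\eta*\mu_X)(0)\,f(0)\big]\le C\|f\|_2. \tag{2.1}$$

## 3. Static tools: the dual solution, its tree and its regularity

### 3.1 Laguerre cells and a weighted spanning tree

For $w\in\mathbb R^n$, set
$$a(x)=\min_j\big(\tfrac12\|x-Y_j\|^2-w_j\big),\qquad s(x,Y_j)=\tfrac12\|x-Y_j\|^2-w_j-a(x)\ge0 .$$
We call $s$ the *slack*. If $y$ is a lift of $Y_j$, let $A_y(x)=\langle x,y\rangle-|y|^2/2+w_j$. Then
$$\psi(x):=|x|^2/2-a(x)=\max_yA_y(x)$$
is convex. The *cell* $V_y=\{\psi=A_y\}$ is a compact convex polygon, possibly degenerate or empty. Let $V_j\subset\mathbb T$ be its projection, and $v_j$ its area.

For $j\ne k$, define a measure $\sigma_{jk}$ on $V_j\cap V_k$ as follows. On the common side of $V_y$ and $V_{y'}$, where $y$ and $y'$ lift $Y_j$ and $Y_k$, it is length divided by $|y-y'|$. Its total mass $\kappa_{jk}$ is the *conductance* of the edge $\{j,k\}$.

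Call $w$ *basic* if $w_n=0$, each of $X_1,\dots,X_{n-1}$ lies in exactly two of the cells $V_j$, and the resulting pairs of labels $e_1,\dots,e_{n-1}$ form a spanning tree $T$ of $[n]$.

**Proposition 3.1.** *Almost surely, there is exactly one basic $w$. Conditionally on $Y$:*

1. *$(v_1,\dots,v_n)$ is uniform on the simplex $\{v\ge0,\ \sum_jv_j=n\}$;*
2. *given also $w$, the law of $T$ is proportional to $\prod_{e\in T}\kappa_e$;*
3. *given also $e_1,\dots,e_{n-1}$, the points $X_i$, $i<n$, are independent with laws $\sigma_{e_i}/\kappa_{e_i}$.*

Spanning trees attached to optimal assignments are studied by Caracciolo, Sicuro and Sportiello [7]. Mordant [19] computes the density of a rooted dual solution of the mean-field problem by the matrix-tree theorem. The computation below is of that type, and is also akin to Postnikov's volume formula [20].

**Proof.** Suppose that $w$ is basic, and let $j\in[n]$. Send each $X_i$, $i<n$, to the endpoint of $e_i$ that is farther from $j$ in $T$. This is a bijection onto $[n]\setminus\{j\}$ with zero slack. The least cost of a bijection onto this set is therefore
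$$H_j=\sum_{i<n}a(X_i)+\sum_{k\ne j}w_k.$$
Hence $w_j=H_n-H_j$, which proves uniqueness.

Fix $Y$ such that no three lifts with distinct labels are collinear. For every $w$, only finitely many points of $\mathbb T$ then lie in three cells. Fix a list $e=(e_1,\dots,e_{n-1})$ that forms a spanning tree. For $e_i=\{j,k\}$, put
$$g_i(x)=\tfrac12\|x-Y_j\|^2-\tfrac12\|x-Y_k\|^2.$$
The equations $w_j-w_k=g_i(X_i)$ determine $(w_1,\dots,w_{n-1})$ from the values $g_i(X_i)$ by a linear map of determinant $\pm1$. Also $|\nabla g_i(x)|=|y-y'|$, where $y,y'$ are the lifts of $Y_j,Y_k$ nearest to $x$. By the coarea formula, on the event that a basic vector exists and has list $e$, the law of $(w,X_1,\dots,X_{n-1})$ is
$$n^{1-n}\,dw\,\prod_{i<n}\sigma_{e_i}(dx_i). \tag{3.1}$$
Summing over lists, $w$ has the sub-probability density $(n-1)!\,n^{1-n}Z(w)$, where $Z=\sum_T\prod_{e\in T}\kappa_e$.

The coarea formula also shows that $w\mapsto v$ is Lipschitz, with $\partial v_j/\partial w_k=-\kappa_{jk}$ almost everywhere for $j\ne k$. Since $\sum_jv_j=n$, the matrix-tree theorem identifies $Z$ as the Jacobian of $(w_j)_{j<n}\mapsto(v_j)_{j<n}$.

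By Kantorovich duality for transport from Lebesgue measure to $\sum_jv_j\delta_{Y_j}$, the image of this map contains the open simplex. That simplex has volume $n^{n-1}/(n-1)!$. The area formula now shows that our density has mass at least one. Its mass is therefore exactly one, and almost every point of the simplex has exactly one preimage. This proves existence and (1). Assertions (2) and (3) follow from (3.1). ∎

From now on, $w$ is the basic vector. Let $o$ label the cell that contains $X_n$, and root $T$ at $o$. Sending $X_n$ to $Y_o$, and each other $X_i$ to the child endpoint of $e_i$, gives a matching of zero slack. This matching is optimal, so
$$e_i=\{M(i),\ \text{the parent of }M(i)\}\qquad(i<n). \tag{3.2}$$
Given $(Y,w)$, the root is independent of $T$, because $T$ does not depend on $X_n$. By exchangeability of the $X_i$, the label $o=M(n)$ is uniform and independent of $Y$.

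Let $\mathcal P$ be the set of pairs $(x,x+D_i)$, where $i\in[n]$ and $x$ lifts $X_i$. Each $(x,y)\in\mathcal P$ satisfies $y\in\partial\psi(x)$, so $\mathcal P$ is cyclically monotone. We set
$$u(x)=\nabla\psi(x)-x=-\nabla a(x).$$
This is a stationary periodic gradient, and $|u|\le L$.

### 3.2 The displacement varies slowly

**Proposition 3.2.** *There is a stationary field $\Lambda\ge1$, with $\|\Lambda\|_p\le C_p$ for every $p<\infty$, that has the following properties for each $z\in\mathbb R^2$.*

*(a) If $y\in\partial\psi(x)$ and $y'\in\partial\psi(x')$, then*
$$|(y-x)-(y'-x')|\le\Lambda(z)\,(1+|x-z|+|x'-z|)^{1/3}.$$

*(b) If $R\ge1$ and $f$ is Lipschitz and supported in $B_R(z)$, then*
$$\Big|\int f\,(d\mu_X-dx)\Big|\le\Lambda(z)R^{7/3}\operatorname{Lip}f .$$

Note that (b) implies $\mu_X(B_R(z))\le C\Lambda(z)R^2$ for $R\ge1$.

We use three published results. To state the third, for a measure $\mu$ and a disc $B$ of radius $R$, set $\nu=\mu(B)/|B|$ and
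$$\mathcal D(\mu,B)=R^{-2}W_2^2(\mu|_B,\nu\mathbf 1_B)+R^2(\nu-1)^2/\nu ,$$
where $W_2$ is the Wasserstein distance.

**(I1)** [1, 4] We have $\mathbb EH\le Cn\log n$.

**(I2)** [17, 12] Fix a square or a disc, and $p<\infty$. Except with probability $C_pN^{-p}$, the empirical law of $N\geq 2$ independent uniform points is within $\infty$-Wasserstein distance $C_p(\log N)^{3/4}N^{-1/2}$ of the uniform law.

**(I3)** [14, Theorem 1.4 and Lemma 2.9] Consider a cyclically monotone set of pairs $(x,y)$ with locally finite marginal counting measures $\mu,\mu'$. Put
$$E=R^{-2}\sum_{x\in B_R\text{ or }y\in B_R}|y-x|^2,\qquad \mathcal D=\mathcal D(\mu,B_R)+\mathcal D(\mu',B_R).$$
For each small $\delta>0$ there are $\varepsilon_\delta,C_\delta>0$ such that, if $E+\mathcal D\le\varepsilon_\delta R^2$, then some vector field $f$ satisfies
$$R^{-2}\sum_{x\in B_{R/6}\text{ or }y\in B_{R/6}}|y-x-f(x)|^2\le\delta E+C_\delta\mathcal D, \tag{3.3}$$
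$$\sup_{B_{R/3}}\big(|f|^2+R^2|\nabla f|^2\big)\le C(E+\mathcal D).$$
Moreover, every pair in (3.3) has $|y-x|\le CR^{1/2}(E+\mathcal D)^{1/4}$. Here $C$ is absolute.

The next lemma is a Campanato iteration, as in [14, 15].

**Lemma 3.3.** *There are random variables $\rho_i\ge1$, with $\sum_i\mathbb E\rho_i^p\le C_pn$ for every $p$, such that*
$$|D_i-D_j|\le C\big(\|X_i-X_j\|^{1/4}+\rho_i^2+\rho_j^2\big)\quad\text{for all }i,j.$$
*They are unchanged by translations in the grid $\mathcal G=(L/\lfloor L\rfloor)\mathbb Z^2$.*

**Proof.** Call a disc $B$ of radius $R\in[1,L/2]$ *$X$-typical* if $\mathcal D(\mu_X,B)\le R^{1/2}$, and define *$Y$-typical* likewise. By binomial concentration and (I2), a given disc is atypical with probability at most $C_pR^{-p}$. A large typical disc contains between $R^2$ and $4R^2$ points of the sample concerned.

We will choose constants $\theta<1/12$, $A$ and $R_*$. Set $R_k=\theta^kL/2$. Let $\rho_i$ be the maximum of $R_*$ and of those $R_k\geq1$ for which one of the following holds:

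- some $X$-atypical disc of radius $R_k$ is centred at a grid point within distance $R_k^2$ of $X_i$;
- some $Y$-atypical disc of radius $R_k$ is centred at a grid point within distance $R_k^2$ of $Y_{M(i)}$.

If $H>L^{5/2}$, set instead $\rho_i=L$. By (I2), this has probability at most $C_pL^{-p}$.

Since $M$ is a bijection, an atypical disc affects at most as many indices $i$ as there are sample points within $R_k^2$ of its centre. Summing over the at most $n$ centres and using Cauchy–Schwarz, the mean number of indices affected at scale $R_k$ is at most $C_pnR_k^{-p}$. This gives the moment bound.

Since $|D_i|\le L$, we may assume that $\rho_i,\rho_j<R_0$. Fix a lift $(x_i,y_i)\in\mathcal P$ of the $i$th pair, and a grid point $z_i$ within distance $2$ of $x_i$. For $h\in\mathcal G$, let
$$E(h,R)=R^{-2}\sum|y-x-h|^2,$$
the sum being over $(x,y)\in\mathcal P$ with $x\in B_R(z_i)$ or $y-h\in B_R(z_i)$. For as long as $R_k>\rho_i$, we construct $h_k\in\mathcal G$ with
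$$E(h_k,R_k)\le AR_k^{1/2},\qquad|h_k-h_{k-1}|\le CA^{1/2}R_{k-1}^{1/4}\quad(k\geq1). \tag{3.4}$$
The first bound holds for $h_0=0$ if $A$ is large, because $H\le L^{5/2}$.

Suppose that $h_k$ has been found and that $R_{k+1}>\rho_i$. Write $R=R_k$. The term $(x_i,y_i)$ in $E(h_k,R)$ gives
$$|D_i-h_k|\le A^{1/2}R^{5/4}. \tag{3.5}$$
If $R_*$ is large, then $z_i+h_k$ is within $R^2$ of $y_i$. Thus (I3) applies to the pairs $(x-z_i,y-h_k-z_i)$, with $\mathcal D\le2R^{1/2}$. Let $h_{k+1}$ be a grid point nearest to $h_k+f(0)$. This gives the second bound in (3.4).

For large $R_*$, the point $z_i+h_{k+1}$ is within $(\theta R)^2$ of $y_i$. Both discs that define $E(h_{k+1},\theta R)$ are then typical, so this sum has at most $C\theta^2R^2$ terms. Each of its pairs occurs in (3.3), and satisfies $|x-z_i|\le2\theta R$ by the last assertion of (I3). Therefore
$$E(h_{k+1},\theta R)\le C\theta^{-2}(\delta A+C_\delta)R^{1/2}+C\theta^2AR^{1/2}+C.$$
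Choose $\theta$ small, then $\delta$ small, then $A$ large, and finally $R_*$ large. The right side is then at most $A(\theta R)^{1/2}$, which completes the induction.

At the last index, $R_k\le\rho_i/\theta$. Applying (3.5) there and summing the increments in (3.4) gives, whenever $R_k>\rho_i$,
$$|D_i-h_k|\le C(R_k^{1/4}+\rho_i^2),\qquad R_k^{-2}\sum_{x\in B_{R_k}(z_i)}|y-x-D_i|^2\le C(R_k^{1/2}+\rho_i^4). \tag{3.6}$$

Put $d=\|X_i-X_j\|+\rho_i+\rho_j$. If $d\ge R_1$, the lemma follows from the first bound in (3.6) with $k=0$. Otherwise, let $R_{k+1}$ be the smallest radius exceeding $d$, and choose the lift $x_j$ nearest to $x_i$. The disc $B_{R_{k+1}}(z_i)$ contains at least $cR_k^2$ lifted $X$-points. It lies in both $B_{R_k}(z_i)$ and $B_{R_k}(z_j)$. Averaging over these points and using the second bound in (3.6), for $i$ and for $j$, proves the lemma. ∎

**Proof of Proposition 3.2.** Let $\Lambda(z)$ be the least constant $\ge1$ for which (a) and (b) hold. This field is stationary, so we take $z=0$. For dyadic $R\ge1$, consider three random variables:

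- the maximum of $|D_i-D_j|$ over points with lifts in $B_R$;
- the greatest distance from a point of $B_R$ to the lifted $X$-sample;
- the supremum of $R^{-2}|\int f\,(d\mu_X-dx)|$ over $1$-Lipschitz $f$ supported in $B_R$.

Each has $L^p$-norm at most $C_pR^{1/4}$. For the first, use Lemma 3.3: grid invariance bounds $\mathbb E\sum_{X_i\in B_R}\rho_i^q$ by $C_qR^2$ for every $q$. For the second, use a union bound on empty discs.

For the third, when $R\le L/2$, the variable is at most $CR^{1/4}$ if $B_R$ is typical, and is always at most $C(\mu_X(B_R)+R^2)$. When $R>L/2$, periodize $f$. This multiplies its Lipschitz constant by at most $C(R/L)^2$, and (I2) applies on the fundamental square.

Summing over $R$, we obtain $\Lambda_0\ge1$, with all moments bounded, such that the three variables are at most $\Lambda_0R^{1/3}$ for every dyadic $R$. This gives (b).

Let $h$ be the displacement of the $X$-point nearest to the origin. For every $b\in\mathbb R^2$, there is a pair $(x',y')\in\mathcal P$ with
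$$|x'-b|,\ |y'-h-b|\le\delta(b):=C\Lambda_0^2(1+|b|)^{1/3}.$$
Given $y\in\partial\psi(x)$, set $e=y-x-h$ and $b=x+e/2$. Monotonicity of $\partial\psi$ yields
$$0\le\langle x-x',y-y'\rangle\le-|e|^2/4+|e|\,\delta(b)+\delta(b)^2.$$
Thus $|e|\le5\delta(b)$, and hence $|e|\le C\Lambda_0^3(1+|x|)^{1/3}$. This gives (a). ∎

## 4. The supercritical overlap: proving Theorem 1.1(2)

### 4.1 A linearization with bounded error

Let $K^{(r)}=\nabla\Delta^{-1}(\eta_r-1/n)$ on $\mathbb T$, with $\eta_r$ periodized. Put $K=K^{(1)}$ and $\bar K=\eta*K$. These kernels are odd.

On the fundamental square, the Green function of $\mathbb T$ is $(2\pi)^{-1}\log|x|$ plus a constant plus a fixed smooth function of $x/L$. Consequently,
$$|\nabla^mK(x)|\le C_m(1+\|x\|)^{-1-m},\qquad\int_{\mathbb T}\langle\vartheta,\bar K\rangle^2\,dx\asymp|\vartheta|^2\log n\quad(\vartheta\in\mathbb R^2). \tag{4.1}$$
Define $F_X=\bar K*\mu_X$, $F_Y=\bar K*\mu_Y$ and
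$$\xi_i=D_i-F_X(X_i)+F_Y(Y_{M(i)}).$$

**Proposition 4.1.** *We have $\mathbb E|\xi_1|^2\le C$.*

**Proof.** Write $\mu=\mu_X$. Since the points $X_j+D_j$ enumerate the $Y$-sample,
$$\xi_i=\int\eta(z-X_i)\,\big(D_i+S_i(z)\big)\,dz,$$
where
$$S_i(z)=\sum_j\big[K(z-X_j+D_i-D_j)-K(z-X_j)\big].$$
Let $O_*(1)$ denote a quantity dominated by the value at $z$ of a stationary field all of whose moments are bounded uniformly in $n$. By Jensen's inequality and (2.1), it suffices to show that
$$D_i+S_i(z)=O_*(1)\qquad\text{whenever }\|z-X_i\|\le1. \tag{4.2}$$

The operator $\nabla^2\Delta^{-1}$ is bounded on $L^p(\mathbb T)$ for $1<p<\infty$, with a norm that by scaling does not depend on $L$. It is therefore bounded on stationary fields for $\|\cdot\|_p$. Convolution with $\nabla K^{(r)}$ is this operator composed with convolution by $\eta_r$.

Set $u_r=\eta_r*u$. Proposition 3.2 gives, for $r\ge1$ and $|x-z|\le2r$,
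$$|u_r(x)-u_r(z)|+|u_r(x)-u_{2r}(x)|+r|\nabla u_r(x)|+r|\nabla u_{2r}(x)|\le C\Lambda(z)r^{1/3}, \tag{4.3}$$
$$|\eta_r*\mu(z)-1|\le C\Lambda(z)r^{-2/3}. \tag{4.4}$$

*Step 1: Taylor expansion.* Put $r_j=\|z-X_j\|$, so that $|D_i-D_j|\le\Lambda(z)(2+r_j)^{1/3}$. If $r_j\ge C\Lambda(z)^{3/2}$, this is at most $r_j/2$. By (4.1), the second-order remainder in the $j$th term of $S_i$ is then at most $C\Lambda(z)^2r_j^{-7/3}$. These bounds sum to $O_*(1)$, because $\mu(B_R(z))\le C\Lambda(z)R^2$. The number and the size of the other remainders are bounded by powers of $\Lambda(z)$. Hence
$$S_i(z)=\sum_j\nabla K(z-X_j)(D_i-D_j)+O_*(1).$$

*Step 2: the main term.* Define $\beta=\sum_j(D_j-u_1(X_j))\delta_{X_j}$ and
$$I_r(z)=\int_{\mathbb T}\nabla K^{(r)}(z-x)\,\big(u_r(z)-u_r(x)\big)\,(\mu(dx)-dx).$$
The sum obtained in Step 1 equals
$$(\nabla K*\mu)(z)\,(D_i-u_1(z))-(\nabla K*\beta)(z)+I_1(z)+\int_{\mathbb T}\nabla K(z-x)(u_1(z)-u_1(x))\,dx .$$
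Proposition 3.2 gives $|D_i-u_1(z)|\le C\Lambda(z)$ and $|\eta*\beta(z)|\le C\Lambda(z)^2$. With (4.4) and the operator bound, this shows that the first two terms are $O_*(1)$.

Since $u_1$ is a periodic gradient, the last term equals $-\eta*u_1(z)$, which is $-D_i+O_*(1)$. To prove (4.2), it remains to bound $\|I_1\|_p$.

*Step 3: summation over scales.* With $g_r=u_r-u_{2r}$, we have
$$\begin{aligned}I_r(z)-I_{2r}(z)={}&\int_{\mathbb T}\nabla\big(K^{(r)}-K^{(2r)}\big)(z-x)\,(u_r(z)-u_r(x))\,(\mu(dx)-dx)\\&+\big(\nabla K^{(2r)}*(\mu-1)\big)(z)\,g_r(z)\;-\;\nabla K^{(2r)}*\big(g_r\,(\mu-1)\big)(z).\end{aligned}$$

Because $\eta$ is radial, $K^{(r)}-K^{(2r)}$ is the periodization of a planar kernel supported in $B_{2r}$, whose $m$th derivatives are $O(r^{-1-m})$. By (4.3), the first term tests $\mu-1$ against a planar function supported in $B_{2r}(z)$ with Lipschitz constant at most $C\Lambda(z)r^{-8/3}$. By Proposition 3.2(b), this term is at most $C\Lambda(z)^2r^{-1/3}$.

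The same argument bounds $\eta_{2r}*(g_r(\mu-1))(z)$ by $C\Lambda(z)^2r^{-1/3}$. The third term therefore has $\|\cdot\|_p$-norm at most $C_pr^{-1/3}$. So does the second, by (4.3), (4.4) and Hölder's inequality.

For fixed $n$, $u_r\to0$ uniformly as $r\to\infty$, and so $I_r\to0$. Summing over dyadic $r$ gives $\|I_1\|_p\le C_p$. ∎

### 4.2 The upper bound

Let $\mathcal S_X$ and $\mathcal S_Y$ be the sets of labels resampled during $[0,t]$. Put $J=M^0(1)$ and
$$\Delta_t=(F_X^t-F_X^0)(X_1^0)-(F_Y^t-F_Y^0)(Y_J^0).$$

The new positions of the points labelled by $\mathcal S_X$ are exchangeable given everything else. Hence
$$\mathbb P\big(M^t(1)=J,\ 1\in\mathcal S_X\big)\le\mathbb E\big[\,|\mathcal S_X|^{-1};\,1\in\mathcal S_X\big]\le1/n.$$
The same bound holds with $J\in\mathcal S_Y$ in place of $1\in\mathcal S_X$. Thus $q_n(t)\le\mathbb P(\mathsf A)+2/n$, where
$$\mathsf A=\{M^t(1)=J,\ 1\notin\mathcal S_X,\ J\notin\mathcal S_Y\}.$$

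On $\mathsf A$ we have $\Delta_t=\xi_1^0-\xi_1^t$. Time reversal preserves $\mathsf A$ and exchanges $\xi_1^0$ with $\xi_1^t$. Therefore
$$\mathbb P(\mathsf A)\le2\,\mathbb P\big(\mathsf A,\ |\xi_1^t|\le|\xi_1^0|\big)\le2\,\mathbb P\big(|\Delta_t|\le2|\xi_1^0|\big). \tag{4.5}$$

Condition on the time-zero samples, on $Y^t$ and on $\mathcal S_X$, and write $N=|\mathcal S_X|$. Then $\xi_1^0$ is fixed, and $\Delta_t$ is a fixed vector plus a sum of $N$ independent copies of $\bar K(U)$, where $U$ is uniform on $\mathbb T$. By (4.1) and oddness, for $|\vartheta|\le c_0$,
$$0\le\mathbb E\,e^{\mathrm i\langle\vartheta,\bar K(U)\rangle}\le\exp\big(-c|\vartheta|^2n^{-1}\log n\big).$$

Esseen's inequality [10] bounds the probability that a planar random vector lies in a given disc of radius $\lambda$ by $C(1+\lambda)^2$ times the integral of the modulus of its characteristic function over $\{|\vartheta|\le c_0\}$. The conditional probability of the last event in (4.5) is thus at most
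$$C\,(1+|\xi_1^0|)^2\,\frac{n}{(N+1)\log n}.$$
The variable $N$ is binomial with parameters $n$ and $1-e^{-t}\ge t/2$. It is independent of $\xi_1^0$, and $\mathbb E(N+1)^{-1}\le2/(nt)$. Proposition 4.1 now gives $q_n(t)\le C/\tau+2/n$. Since $\tau\le\log n$ and $q_n\le1$, the upper bound follows.

### 4.3 The lower bound

Define a set of candidate partners for $X_1$ by
$$\mathcal J=\big\{j:\ \|X_1+F_X(X_1)-Y_j-F_Y(Y_j)\|\le R\big\}.$$
By translation invariance of the $X$-sample, $X_1+F_X(X_1)$ is uniform on $\mathbb T$. It is independent of $Y$. Hence $\mathbb E|\mathcal J|\le\pi R^2$.

Let $t'=t/2$. With probability $e^{-t}\ge e^{-1}$, neither $X_1$ nor $Y_J$ is resampled by time $t'$. On this event, $J\in\mathcal J^{t'}$ as soon as $|\xi_1^0|+|\Delta_{t'}|\le R$.

The second moment of $\Delta_{t'}$ on this event is at most $C\tau$. Indeed, given $X_1^0$, its $X$-part is a sum of $n-1$ independent centred terms, each with second moment at most $Ctn^{-1}\log n$. The $Y$-part is treated in the same way, since $J$ is independent of the process $Y$.

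Take $R=C_1(1+\tau)^{1/2}$ with $C_1$ large. By Markov's inequality and reversibility,
$$\mathbb P\big(M^{t'}(1)\in\mathcal J^0\big)=\mathbb P\big(J\in\mathcal J^{t'}\big)\ge1/4.$$
Let $p_j$ be the conditional probability that $M^{t'}(1)=j$ given the time-zero samples. Reversibility and the Markov property give $q_n(t)=\mathbb E\sum_jp_j^2$. By Cauchy–Schwarz,
$$\frac1{16}\le\Big(\mathbb E\sum_{j\in\mathcal J^0}p_j\Big)^2\le\mathbb E|\mathcal J^0|\cdot q_n(t)\le C(1+\tau)\,q_n(t).$$
This completes the proof of Theorem 1.1(2). ∎

## 5. The subcritical overlap: proving Theorem 1.1(1)

In this section, $a$, $\psi$, $s$ and $T$ belong to time zero. For $i<n$, define the *gap*
$$\gamma_i=\min_{k\notin e_i}s(X_i,Y_k).$$
The *height* of a vertex of $T$ is the greatest length of a path that descends from it. The two static facts that we need are proved in Section 6.

**Proposition 5.1 (Few near ties).** *For $\varepsilon\in[1/n,1]$,*
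$$\mathbb E\,\#\{i<n:\gamma_i\le\varepsilon\}\le Cn\,\varepsilon^{1/20}.$$

**Proposition 5.2 (Few tall vertices).** *For integers $2\le R\le n^{1/10}$, the mean number of vertices of height at least $2R^4$ is at most $Cn(\log R)^{-1/6}$.*

### 5.1 The later matching has little slack at time zero

Extend the slack to all $x,y\in\mathbb T$ by
$$b(y)=\min_x\big(\tfrac12\|x-y\|^2-a(x)\big),\qquad s(x,y)=\tfrac12\|x-y\|^2-a(x)-b(y)\ge0.$$
Every cell is nonempty, so $b(Y_j)=w_j$, and the two definitions of $s$ agree.

**Lemma 5.3.** *We have $\mathbb E\sum_is\big(X_i^t,Y^t_{M^t(i)}\big)\le C\tau n$.*

**Proof.** The sum equals $H^t-\sum_ia(X_i^t)-\sum_jb(Y_j^t)$, and vanishes at $t=0$. Given the time-zero samples, the mean of $\sum_ia(X_i^t)+\sum_jb(Y_j^t)$ is
$$e^{-t}H^0+(1-e^{-t})\int_{\mathbb T}(a+b).$$
Since $\mathbb EH^t=\mathbb EH^0$, the expectation in the lemma is
$$(1-e^{-t})\Big(\mathbb EH+\mathbb E\int_{\mathbb T}s(y,y)\,dy\Big). \tag{5.1}$$

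Let $\psi$ be differentiable at $y\in\mathbb R^2$, and let $x$ minimize $\frac12|x-y|^2-a(x)$. Then $y\in\partial\psi(x)$, and convexity gives
$$s(y,y)=\psi(y)-\psi(x)-\langle y,y-x\rangle\le\langle u(y),y-x\rangle .$$
Proposition 3.2(a), applied at $z=y$, gives $|y-x|\le C(|u(y)|+\Lambda(y)^{3/2})$. Hence $s(y,y)\le C(|u(y)|^2+\Lambda(y)^3)$.

To bound $\|u\|_2$, take $R=\log n$. Except with probability $e^{-cR^2}$, the disc $B_R$ contains at least $R^2$ of the $X_i$. In that case,
$$|u(0)|^2\le CR^{-2}\sum_{X_i\in B_R}|D_i|^2+C\Lambda(0)^2R^{2/3}.$$
Otherwise, we use $|u|\le L$. Stationarity and (I1) give $\|u\|_2^2\le C\log n$. Thus (5.1) is at most $Ctn\log n$. ∎

### 5.2 Proof of Theorem 1.1(1)

By Theorem 1.1(2), $q_n(C_2/\log n)\le1/2$ for some constant $C_2\ge1$. Since $q_n$ is convex and $q_n(0)=1$, we obtain $1-q_n(t)\ge\tau/(2C_2)$. This is the lower bound.

If $\tau<n^{-2}$, the probability that any clock rings by time $t$ is at most $2nt\le2\tau^{1/2}$, and the upper bound follows. Suppose then that $n^{-2}\le\tau\le1/2$.

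Call $i$ *exceptional* if $i=n$, or $i\in\mathcal S_X$, or $M^t(i)\in\mathcal S_Y$, or $M^t(i)\notin e_i$. Let $N_{\rm ex}$ be the number of such indices. An index that is exceptional only for the last reason contributes at least $\gamma_i$ to the sum in Lemma 5.3. With $\varepsilon=\tau^{1/2}$, Proposition 5.1 therefore gives
$$\mathbb EN_{\rm ex}\le1+2tn+Cn\varepsilon^{1/20}+C\tau n/\varepsilon\le Cn\tau^{1/40}.$$

Colour the vertex $M^0(i)$ red if $i$ is not exceptional and $M^t(i)\ne M^0(i)$. By (3.2), $M^t(i)$ is then the parent of this vertex.

Let $j$ be red. Its time-zero partner has left it, so $j=M^t(i')$ for an index $i'$ with $M^0(i')\ne j$. Either $i'$ is exceptional, or $M^0(i')$ is a red child of $j$. Repeating this step, we descend until we reach a vertex $M^t(i')$ with $i'$ exceptional.

A red vertex of height less than $h$ thus lies fewer than $h$ generations above one of these $N_{\rm ex}$ vertices. Consequently,
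$$n\big(1-\mathcal O_n(t)\big)\le(h+1)N_{\rm ex}+\#\{\text{vertices of height at least }h\}.$$
Take $R=\lceil\tau^{-1/200}\rceil$, which lies in $[2,n^{1/10}]$, and $h=2R^4$. Proposition 5.2 yields
$$1-q_n(t)\le C\tau^{1/40-1/50}+C(\log R)^{-1/6}\le C(\log\tau^{-1})^{-1/6}.\qquad∎$$

## 6. Near ties and tall vertices: deriving Propositions 5.1 and 5.2

We use standard facts about weighted spanning trees from [18]: Kirchhoff's formula, the Dirichlet principle, the spatial Markov property and the Aldous–Broder algorithm.

### 6.1 Good vertices, and an energy inequality

Let $10\le\ell\le L/100$. Say that $j\in[n]$ is *$\ell$-good* if a lift $y_0$ of $Y_j$ has the following two properties.

**(G1)** There is $z\in V_{y_0}$ such that
$$|(y-y_0)-(x-z)|\le\tfrac12(\ell+|x-z|)\quad\text{whenever }y\in\partial\psi(x).$$

**(G2)** The set $\mathcal N$ of lifted $Y$-points within distance $5\ell$ of $y_0$ has at most $\ell^3$ elements. Each has a cell of area at least $\ell^{-3}$. Every triangle formed by $y_0$ and two other elements of $\mathcal N$ has area at least $\ell^{-3}$.

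Goodness is determined by $(Y,w)$.

**Lemma 6.1.** *The mean number of vertices that are not $\ell$-good is at most $Cn/\ell$.*

**Proof.** For $j=M(i)$, take $z=y_0-D_i$. By Proposition 3.2(a), (G1) holds if $C\Lambda(z')^{3/2}\le\ell$ for some $z'$ within distance one of $X_i$. Apply (2.1) to the indicator of $\{C\Lambda^{3/2}>\ell\}$ to bound the mean number of failures of (G1).

For (G2), we have $\mathbb E|\mathcal N|\le C\ell^2$. Proposition 3.1(1) gives $\mathbb P(v_k\le\ell^{-3}\mid Y)\le\ell^{-3}$. The mean number of triangles that are too small is at most
$$C\int_{B_{5\ell}}\ell\cdot\frac{\ell^{-3}}{|y|}\,dy\le C/\ell.$$
Markov's inequality bounds the probability of each of the three failures by $C/\ell$. ∎

Let $j$ be good, with $y_0$ and $z$ as above. For $y\in\partial\psi(x)$, (G1) implies
$$|x-z|\le\ell+2|y-y_0|,\qquad|y-y_0|\le\tfrac12(\ell+3|x-z|). \tag{6.1}$$
Thus $V_{y_0}$ lies within distance $\ell$ of $z$. If $V_y$ is adjacent to $V_{y_0}$, then $|y-y_0|\le2\ell$, and $V_y$ lies within distance $5\ell$ of $z$.

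The polygon $V_{y_0}$ has at least three neighbours, so the triangle condition gives $|y-y_0|\ge c\ell^{-4}$ for each of them. Its perimeter is at most $2\pi\ell$. Hence
$$\kappa(j):=\sum_k\kappa_{jk}\le C\ell^5. \tag{6.2}$$

The measure $m=\Delta\psi$ has density $|y-y'|$ with respect to length on the common side of $V_y$ and $V_{y'}$. The divergence theorem for $\nabla\psi-y_0$, together with (6.1), gives
$$m(B_R(z))\le CR^2\qquad(R\ge\ell). \tag{6.3}$$

For $f:[n]\to\mathbb R$, let $\mathcal E(f)=\sum_{\{j,k\}}\kappa_{jk}(f_j-f_k)^2$. Regard $f$ also as a function on $\mathbb T$ that is constant on cells. Its variation measure $|Df|$ is the size of its jump times length. By Cauchy–Schwarz, for every $g\ge0$ on $\mathbb T$,
$$\Big(\int g\,d|Df|\Big)^2\le\mathcal E(f)\int g^2\,dm. \tag{6.4}$$

### 6.2 Near ties are rare: the proof of Proposition 5.1

Condition on $(Y,w)$. Let $j$ be $\ell$-good, and let $V_{y'}$ share a side with $V_{y_0}$, where $y'$ lifts $Y_k$.

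We first bound the effective resistance $\mathcal R_{jk}$. Suppose that $f_j=1$ and $f_k=0$. Let $B=B_{5\ell}(z)$, and let $\bar f$ be the mean of $f$ over $B$. By (G2), the $L^1$ Poincaré inequality, (6.4) and (6.3),
$$\ell^{-3}\le\int_B|f-\bar f|\le C\ell\,|Df|(B)\le C\ell^2\,\mathcal E(f)^{1/2}.$$
The Dirichlet principle gives $\mathcal R_{jk}\le C\ell^{10}$.

By Kirchhoff's formula, $\{j,k\}\in T$ with probability $\kappa_{jk}\mathcal R_{jk}$. Proposition 3.1(3) then shows that the mean number of $i$ with $e_i=\{j,k\}$ and $\gamma_i\le\varepsilon$ is
$$\mathcal R_{jk}\;\sigma_{jk}\big\{x:\ s(x,Y_l)\le\varepsilon\text{ for some }l\ne j,k\big\}. \tag{6.5}$$

Suppose that $x\in V_{y_0}\cap V_{y'}$ belongs to this set. Then $\psi(x)-A_{y''}(x)\le\varepsilon$ for a lift $y''$ of $Y_l$. Move a unit distance from $x$ in the direction $y''-y_0$. The function $A_{y''}-A_{y_0}$ increases by $|y''-y_0|$, whereas $\psi-A_{y_0}$ increases by at most $3\ell$, by (6.1). Since $A_{y''}\le\psi$, we find that $|y''-y_0|\le3\ell+1$. Thus $y''\in\mathcal N$.

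Along the side $V_{y_0}\cap V_{y'}$, the function $\psi-A_{y''}$ is nonnegative and affine. The modulus of its slope is the distance from $y''$ to the line through $y_0$ and $y'$. The set on which it is at most $\varepsilon$ therefore has $\sigma_{jk}$-measure at most
$$\frac{\varepsilon}{2\operatorname{area}(y_0,y',y'')}\le\varepsilon\ell^3.$$

There are at most $\ell^3$ choices for each of $y'$ and $y''$. Summing (6.5) over $k$ thus gives at most $C\varepsilon\ell^{19}$ for each good $j$. The indices $i$ for which $M(i)$ is not good are counted by Lemma 6.1. Hence
$$\mathbb E\,\#\{i<n:\gamma_i\le\varepsilon\}\le Cn\big(\ell^{-1}+\varepsilon\ell^{19}\big).$$
Take $\ell=\varepsilon^{-1/20}$. If this is less than $10$, the proposition is trivial. ∎

### 6.3 A lemma on rooted forests

The proof of the next lemma adapts Hutchcroft's use of a time-indexed Aldous–Broder algorithm [16].

**Lemma 6.2.** *In a finite connected network, let $B$ be a nonempty set of vertices, and let $j\notin B$. Let $F$ be the weighted spanning forest rooted at $B\cup\{j\}$. For integers $h_1,h_2\ge1$, define two events:*

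- *$\mathsf{Tall}$: the vertex $j$ has height at least $h_1+h_2$ in $F$;*
- *$\mathsf{Fork}$: at least two descendants of $j$ at depth $h_1$ have height at least $h_2$.*

*Suppose that every self-avoiding path of $h_1$ steps from $j$ that avoids $B$ has effective conductance at least $\lambda$ to $B$. Then*
$$\mathbb P(\mathsf{Tall})\le4\kappa(j)/\lambda+2\,\mathbb P(\mathsf{Fork}).$$

**Proof.** We may assume that $\lambda\ge2\kappa(j)$. Put $S=B\cup\{j\}$. For each $v\in S$ and $x\notin S$, start excursions at the times of a Poisson process of rate $\kappa_{vx}$. Each excursion steps from $v$ to $x$, and then follows the network random walk until it reaches $S$.

For $r\ge0$, order the excursions that start after time $r$ by their starting times. Let $F_r$ consist of the edges by which they first enter the vertices outside $S$. By the Aldous–Broder algorithm on the network with $S$ contracted, $F_r$ has the law of $F$. It is independent of the excursions that start in $[0,r]$. Set $r=2/\lambda$.

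Except with probability $r\kappa(j)$, no excursion starts from $j$ during $[0,r]$. Suppose that none does, and that $F_0$ contains a descending path $j,x_1,\dots,x_{h_1+h_2}$. The vertex $x_1$ is first entered from $j$, and so after time $r$. Each $x_{i+1}$ is first entered from $x_i$, and so later still. Thus no $x_i$ is visited during $[0,r]$, and the path also belongs to $F_r$.

If $F_r$ satisfies $\mathsf{Tall}$ but not $\mathsf{Fork}$, it determines the initial segment $P=(j,x_1,\dots,x_{h_1})$ of any such path. Consider walks started along the edges out of $B$, at rates equal to the conductances, and stopped on returning to $B$. The rate at which they hit $P$ is the effective conductance between $B$ and $P$, which is at least $\lambda$. The rate at which they hit $j$ is at most $\kappa(j)$. Hence our excursions visit $P\setminus\{j\}$ at rate at least $\lambda/2$.

The probability that none does so during $[0,r]$ is at most $e^{-1}$. Altogether,
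$$\mathbb P(\mathsf{Tall})\le2\kappa(j)/\lambda+\mathbb P(\mathsf{Fork})+e^{-1}\,\mathbb P(\mathsf{Tall}),$$
and the lemma follows. ∎

### 6.4 Tall vertices are rare: the proof of Proposition 5.2

We may assume that $R$ is large. Set $\ell=(\log R)^{1/6}$, $h_1=R^3$ and $h_2=R^4$.

Call $j$ *admissible* if it is $\ell$-good, fewer than $h_1$ of the $Y$-points lie within distance $2R$ of $Y_j$, and $Y_o$ is not among them. By Lemma 6.1, Markov's inequality and the independence of $o$ and $Y$, the mean number of inadmissible vertices is at most
$$C\big(n/\ell+n/R+R^2\big)\le Cn/\ell .$$

Condition on $(Y,w,o)$, and fix an admissible $j$. Condition further on the path in $T$ from $j$ to $o$, and let $B$ be the set of its vertices other than $j$. The rest of $T$ is the weighted spanning forest rooted at $B\cup\{j\}$. The component of $j$ in this forest consists of $j$ and its descendants in $T$.

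We now verify the hypothesis of Lemma 6.2. Let $P$ be a self-avoiding path of $h_1$ steps from $j$ that avoids $B$. Both $P$ and $B$ contain a vertex whose $Y$-point is farther than $2R$ from $Y_j$. By (6.1), the cell of such a vertex is disjoint from $B_R(z)$. The cells of $P$ have connected union, as do the cells of $B$, and both unions come within distance $\ell$ of $z$. Both therefore meet every circle about $z$ whose radius lies in $(\ell,R)$.

Let $f$ equal one on $P$ and zero on $B$. Its variation along almost every such circle is at least one. Integrating over the radius, and then using (6.4) and (6.3), we obtain
$$\log(R/\ell)\le\int_{\ell<|x-z|<R}\frac{d|Df|}{|x-z|}\le C\big(\mathcal E(f)\log(R/\ell)\big)^{1/2}.$$
Thus Lemma 6.2 applies with $\lambda=c\log R$. By (6.2), and after averaging over the path to the root,
$$\mathbb P\big(j\text{ has height at least }h_1+h_2\mid Y,w,o\big)\le\frac{C\ell^5}{\log R}+2\,\mathbb P(\mathsf{Fork}_j\mid Y,w,o).$$

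It remains to count forks, which we do deterministically. The vertices of height at least $h_2$ form a rooted subtree. Its leaves have disjoint sets of descendants in $T$, each of size at least $h_2$. It therefore has at most $n/h_2$ leaves, and at most $n/h_2$ vertices with two or more children. If $\mathsf{Fork}_j$ occurs, then $j$ lies fewer than $h_1$ generations above such a vertex. So $\mathsf{Fork}_j$ occurs for at most $h_1n/h_2=n/R$ values of $j$.

Since $h_1+h_2\le2R^4$, the mean number of vertices of height at least $2R^4$ is at most
$$Cn\Big(\frac1\ell+\frac{\ell^5}{\log R}+\frac1R\Big)\le Cn(\log R)^{-1/6}.$$
This proves Proposition 5.2, and completes the proof of Theorem 1.1. ∎

## References

1. M. Ajtai, J. Komlós and G. Tusnády. On optimal matchings. *Combinatorica* 4 (1984).
2. D. Aldous. The ζ(2) limit in the random assignment problem. *Random Structures Algorithms* 18 (2001).
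3. L. Ambrosio, F. Glaudo and D. Trevisan. On the optimal map in the 2-dimensional random matching problem. arXiv:1903.12153.
4. L. Ambrosio, F. Stra and D. Trevisan. A PDE approach to a 2-dimensional matching problem. *Probab. Theory Related Fields* 173 (2019).
5. C. Bordenave, G. Lugosi and N. Zhivotovskiy. Noise sensitivity of the top eigenvector of a Wigner matrix. *Probab. Theory Related Fields* 177 (2020).
6. S. Caracciolo, C. Lucibello, G. Parisi and G. Sicuro. Scaling hypothesis for the Euclidean bipartite matching problem. *Phys. Rev. E* 90 (2014).
7. S. Caracciolo, G. Sicuro and A. Sportiello. Spanning trees in the assignment problem: two theorems and two conjectures. arXiv:2608.22308.
8. S. Chatterjee. *Superconcentration and Related Topics.* Springer, 2014.
9. S. Chatterjee and S. Ray. On the stability of solutions to random optimization problems under small perturbations. arXiv:2410.21513.
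10. C.-G. Esseen. On the Kolmogorov–Rogozin inequality for the concentration function. *Z. Wahrsch. Verw. Gebiete* 5 (1966).
11. S. Ganguly and A. Hammond. Stability and chaos in dynamical last passage percolation. arXiv:2010.05837.
12. N. García Trillos and D. Slepčev. On the rate of convergence of empirical measures in ∞-transportation distance. *Canad. J. Math.* 67 (2015).
13. M. Goldman and M. Huesmann. A fluctuation result for the displacement in the optimal matching problem. *Ann. Probab.* 50 (2022).
14. M. Goldman, M. Huesmann and F. Otto. Quantitative linearization results for the Monge–Ampère equation. *Comm. Pure Appl. Math.* 74 (2021); arXiv:1905.09678.
15. M. Huesmann, F. Mattesini and F. Otto. There is no stationary cyclically monotone Poisson matching in 2d. arXiv:2109.13590.
16. T. Hutchcroft. Interlacements and the wired uniform spanning forest. *Ann. Probab.* 46 (2018).
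17. T. Leighton and P. Shor. Tight bounds for minimax grid matching with applications to the average case analysis of algorithms. *Combinatorica* 9 (1989).
18. R. Lyons and Y. Peres. *Probability on Trees and Networks.* Cambridge University Press, 2016.
19. G. Mordant. A central limit theorem for the random assignment problem. arXiv:2608.05123.
20. A. Postnikov. Permutohedra, associahedra, and beyond. *Int. Math. Res. Not.* (2009).
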